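\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\col}{col}

\title{Parity-Constrained Connected Orientations\\ via Dilworth Truncation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Frank and Kir\'aly asked when a graph has a strongly connected, or more generally a $k$-arc-connected, orientation in which every in-degree has a prescribed parity. We give a deterministic polynomial-time algorithm for this problem. It works for every $k$, applies to hypergraphs, and minimizes the number of vertices of wrong parity when no exact solution exists. The proof has two parts: (1) the in-degree vectors of $k$-arc-connected orientations arise from two Dilworth truncations with a complementation in between, and can therefore be represented by subspaces over the free skew field, and (2) polymatroid matching for such subspaces can be solved in deterministic polynomial time.

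\medskip
\noindent\textbf{Keywords:} Submodular functions, Dilworth truncation, Hypergraph orientation, Matroid parity, Noncommutative rank
\end{abstract}

\section{Introduction}

The \emph{Dilworth truncation} of a set function $p\colon 2^V\to\R$ is
\[
p^\vee(S):=\min\Bigl\{\sum_{X\in\cP}p(X)\colon \cP\text{ is a partition of }S\Bigr\},\qquad p^\vee(\emptyset):=0 .
\]
For a submodular function $f$, the truncations $(f-\lambda)^\vee$ underlie the principal partition sequence. B\'erczi, Chandrasekaran, Kir\'aly, and Szabo~\cite{BCKS} recently extended that sequence to partitions separating two terminals, and applied it to hypergraph orientation. Their algorithm singles out one part $S$ of a partition and replaces all other parts by the \emph{complemented truncation}
\[
m(S):=(f-\lambda)^\vee(V\setminus S).
\]
The cost of the partition becomes a submodular function of the one set $S$, on which further conditions can be imposed.

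In this paper, we apply the same device to orientations with parity constraints. The function $m$ absorbs the connectivity requirements of all sets disjoint from $S$. Truncating once more, now over $S$, yields a polymatroid whose bases are the feasible in-degree vectors. Each of these steps has a counterpart in linear algebra, and this makes parity tractable. We first describe the application and then the two results behind it.

\subsection{Parity-Constrained Orientation}

An \emph{orientation} of a hypergraph $G=(V,E)$ chooses a head $h(e)\in e$ for every $e\in E$. The \emph{in-degree} of a vertex is the number of hyperedges of which it is the head. A hyperedge $e$ \emph{enters} $U\subseteq V$ if $h(e)\in U$ and $e\not\subseteq U$. The orientation is \emph{$k$-hyperarc-connected} if at least $k$ hyperedges enter every nonempty proper subset of $V$. For graphs this is $k$-arc-connectivity, and for $k=1$ it is strong connectivity. Given $T\subseteq V$, an orientation is \emph{$T$-odd} if $T$ is the set of vertices of odd in-degree.

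\begin{center}
\fbox{\begin{minipage}{0.94\linewidth}
\textsc{Parity-$k$-Conn-Orient}\\
\textbf{Input:} A hypergraph $G=(V,E)$, a set $T\subseteq V$, and an integer $k\ge1$.\\
\textbf{Goal:} Find a $T$-odd $k$-hyperarc-connected orientation of $G$, or decide that there is none.
\end{minipage}}
\end{center}

Each constraint alone is well understood. A connected graph has a $T$-odd orientation exactly when $|T|+|E|$ is even. Nash-Williams~\cite{NW} showed that a graph has a $k$-arc-connected orientation exactly when it is $2k$-edge-connected. Frank, T.~Kir\'aly, and Z.~Kir\'aly~\cite{FKK} solved the corresponding problem for hypergraphs.

The two constraints have been combined for \emph{rooted} connectivity, where paths are required only from one given vertex. The case $k=1$ goes back to Nebesk\'y~\cite{Neb}. Frank, Jord\'an, and Szigeti~\cite{FJS} gave a partition condition for every $k$, and T.~Kir\'aly and Szab\'o~\cite{KS} extended it to hypergraphs and nonnegative intersecting supermodular requirements. Makai, Pap, and Szab\'o~\cite{MPS} gave a polynomial-time algorithm, which relies on the absence of certain double circuits in the underlying polymatroid.

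The unrooted problem was raised by Frank and Z.~Kir\'aly~\cite{FK}. They characterized the graphs that have a $T$-odd $k$-arc-connected orientation for \emph{every} $T$ with $|T|+|E|$ even, and left the question for a single $T$ open; see also~\cite{Egres}. The partition formula of the rooted case does not carry over to strong connectivity~\cite{KS}. To our knowledge, no polynomial-time algorithm was known, even for graphs with $k=1$. Our main result resolves the complexity of the problem.

\begin{thm}\label{thm:main}
\textsc{Parity-$k$-Conn-Orient} is solvable in deterministic polynomial time, with $k$ part of the input. Moreover, if $G$ has a $k$-hyperarc-connected orientation, then one that minimizes the number of vertices whose in-degree has the wrong parity can be found in deterministic polynomial time.
\end{thm}

\subsection{Symbolic Arrangements}

An \emph{arrangement} $\cL=(L_v)_{v\in V}$ is a family of subspaces of a finite-dimensional right vector space over a skew field. We write $L(S):=\sum_{v\in S}L_v$, and call the submodular function $b(S):=\dim L(S)$ the \emph{rank function} of $\cL$. For $x\in\Z^V$, let $x(S):=\sum_{v\in S}x(v)$, and call $|x|:=x(V)$ the \emph{size} of $x$. The characteristic vector of a set $S$ is $\chi_S$, and $\chi_v:=\chi_{\{v\}}$.

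\begin{defn}[Bases and matchings]
A vector $x\in\Z^V$ is \emph{independent} if $x(S)\le b(S)$ for all $S\subseteq V$. A \emph{base} is an independent vector of size $b(V)$. A vector is \emph{even} if all its entries are even, and a \emph{matching} is an even independent vector. Negative entries are allowed.
\end{defn}

Finding a largest matching takes exponentially many queries for general polymatroids~\cite{JK,L81}. Lov\'asz~\cite{L81} gave a polynomial-time algorithm for subspaces with explicit coordinates. The subspaces that we need are sections by generic hyperplanes, and we do not know how to write such hyperplanes down deterministically; see Raz and Wigderson~\cite{RW} for this difficulty. We therefore keep the coordinates as variables, and we let the variables be noncommuting.

Let $\D$ be the free skew field over $\mathbb{Q}$ on countably many variables~\cite{Cohn}. A \emph{pencil} is a matrix whose entries are affine functions of the variables with rational coefficients. We use only the following facts about $\D$.

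\begin{thm}[\cite{Cohn,FR} and \cite{GGOW,IQS}]\label{thm:nc}
The rank of a pencil over $\D$ is at least the rank of every matrix obtained from it by substituting real numbers for the variables. The rank over $\D$ can be computed in deterministic polynomial time.
\end{thm}

\begin{defn}[Symbolic arrangement]
A \emph{presentation} of a subspace $L\subseteq\D^d$ is a pair $(A,B)$ of pencils with $L=\{B\xi\colon A\xi=0\}$. A \emph{symbolic arrangement} is an arrangement in $\D^d$ given by presentations of its subspaces.
\end{defn}

Theorem~\ref{thm:main} follows from the next two theorems.

\begin{thm}\label{thm:matching}
A maximum-size matching of a symbolic arrangement can be found in deterministic polynomial time.
\end{thm}

\begin{thm}\label{thm:rep}
Let $G=(V,E)$ be a hypergraph with $|V|\ge2$ and with hyperedges of size at least two, and suppose that $G$ has a $k$-hyperarc-connected orientation. One can construct in polynomial time a symbolic arrangement on $V$ with the following property: $y\in\Z^V$ is the in-degree vector of a $k$-hyperarc-connected orientation of $G$ if and only if $y-k\chi_V$ is a base.
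\end{thm}

\paragraph{Origins of the techniques.}
The function $m$, and its use for hypergraph orientation, are taken from~\cite{BCKS}. Describing a crossing submodular system by two truncations goes back to Fujishige~\cite{Fuj} and to Frank and Tardos~\cite{FT}. The geometric form of the Dilworth truncation is due to Lov\'asz~\cite{L77}, and the matrix $R$ of Section~\ref{sec:rep} is of the kind studied by Whiteley~\cite{Wh}.

Our matching algorithm borrows from Lov\'asz~\cite{L80,L81} the notion of a flower, the use of quotients by points, and the idea of storing several matchings and intersecting their spans. It shrinks circuits in the spirit of Edmonds~\cite{Edm} and of~\cite{MPS}. We arrange these ingredients so that the algorithm never reads a coordinate. It asks only for the dimensions of subspaces with short presentations, and Theorem~\ref{thm:nc} supplies the answers.

\section{Matchings in Symbolic Arrangements}\label{sec:matching}

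This section proves Theorem~\ref{thm:matching}. Section~\ref{sec:exchange} gives the exchange properties that we need. Section~\ref{sec:lift} shows how to recover matchings after taking a quotient or shrinking a set. Section~\ref{sec:algo} presents the algorithm, and Section~\ref{sec:impl} bounds its running time. Only the last of these uses that the arrangement is symbolic.

\subsection{Exchange Properties}\label{sec:exchange}

Fix an arrangement $\cL$ with rank function $b$. A \emph{point} is a one-dimensional subspace. For a subspace $Q$, the \emph{quotient} $\cL/Q$ consists of the subspaces $(L_v+Q)/Q$. Its rank function is
\[
b_Q(S)=b(S)-\dim(L(S)\cap Q).
\]
The \emph{excess} of $x\in\Z^V$ is $\ex(x):=\max_{S\subseteq V}(x(S)-b(S))\ge0$. We write $\ex_Q(x)$ for the excess in $\cL/Q$, so $\ex_Q(x)\le\ex(x)+\dim Q$. The vector $x$ \emph{violates} $S$ if $x(S)>b(S)$.

Since $x-b$ is supermodular, its maximizers are closed under union and intersection. In particular, an independent vector $y$ has a largest \emph{tight} set, that is, a largest set $Z(y)$ on which $y$ and $b$ agree. Its \emph{closure} is $\cl(y):=L(Z(y))$. A \emph{flower} is an even vector of excess one. The sets violated by a flower all contain a smallest one, its \emph{circuit}. The following facts are immediate from the definitions.
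\begin{itemize}
\item[(E1)] If $y$ is a matching and $v\notin Z(y)$, then $y+2\chi_v$ is a matching or a flower.
\item[(E2)] If $w$ lies in the circuit of a flower $x$, then $x-2\chi_w$ is a matching.
\item[(E3)] Let $y$ be a matching and $q$ a point. Then $y$ is a matching of $\cL/q$ if $q\not\subseteq\cl(y)$, and a flower of $\cL/q$ otherwise.
\end{itemize}

The first lemma moves a matching to a quotient without creating new tight elements.

\begin{lem}\label{lem:descend}
Let $y$ be a matching, let $q\subseteq\cl(y)$ be a point, and let $D$ be the circuit of $y$ in $\cL/q$. Then $q\subseteq L(D)$. For every $w\in D$, the vector $y-2\chi_w$ is a matching of $\cL/q$ whose tight sets in $\cL/q$ are contained in $Z(y)$.
\end{lem}
\begin{proof}
We have $b_q(D)<y(D)\le b(D)$, so $q\subseteq L(D)$. By (E2), $y-2\chi_w$ is a matching of $\cL/q$. Let $S$ be tight for it. Then $w\notin S$, because $\ex_q(y)=1$. Hence the supermodular function $y-b_q$ is $0$ on $S$, is $1$ on $D$, and is at most $0$ on the proper subset $S\cap D$ of $D$. It follows that
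\[
y(S\cup D)\ge b_q(S\cup D)+1\ge b(S\cup D),
\]
and so $S\cup D\subseteq Z(y)$.
\end{proof}

The next lemma walks from a matching of a quotient towards a larger vector. All constructions in Section~\ref{sec:lift} are instances of it.

\begin{lem}\label{lem:walk}
Let $Q$ be a subspace, $z$ a matching of $\cL/Q$, and $x$ an even vector with $|x|-|z|>\ex_Q(x)$. One can construct an even vector $u$ and a set $D$ such that
\begin{enumerate}
\item $|u|=|z|+2$ and $\ex_Q(u)\le1$, and
\item if $Q'\subseteq Q$ is a subspace and $u$ is not independent in $\cL/Q'$, then $L(D)\cap Q\subseteq Q'$ and $x(D)>b_{Q'}(D)$.
\end{enumerate}
\end{lem}
\begin{proof}
We work in $\cL/Q$. There is an element $v\notin Z(z)$ with $x(v)>z(v)$, since otherwise
\[
x(Z(z))-b_Q(Z(z))=x(Z(z))-z(Z(z))\ge|x|-|z|>\ex_Q(x).
\]
Let $u:=z+2\chi_v$. If $u$ is a matching of $\cL/Q$, then it is independent in every $\cL/Q'$ with $Q'\subseteq Q$, and we stop with $D:=\emptyset$. Otherwise $u$ is a flower by (E1); let $D$ be its circuit.

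Suppose that $u(w)>x(w)$ for some $w\in D$. Then $w\ne v$, since $x$ and $z$ are even. We replace $z$ by $u-2\chi_w$, which is a matching of the same size by (E2), and start again. This decreases $\|x-z\|_1$ by $4$. We may therefore assume that $u\le x$ on $D$.

The first conclusion is clear. For the second, let $u(S)>b_{Q'}(S)$. Then
\[
u(S)>b_{Q'}(S)\ge b_Q(S)\ge u(S)-1.
\]
Thus $D\subseteq S$ and $b_{Q'}(S)=b_Q(S)$. The equality means that $L(S)\cap Q\subseteq Q'$, and hence $L(D)\cap Q\subseteq Q'$. Consequently $b_{Q'}(D)=b_Q(D)<u(D)\le x(D)$.
\end{proof}

\subsection{Lifting Matchings}\label{sec:lift}

We begin with two short consequences of Lemma~\ref{lem:walk}. The first is a form of Lov\'asz's argument for double circuits~\cite{L80}.

\begin{lem}\label{lem:kernel}
Let $x$ be an even vector with $|x|=\mu+4$ and $\ex(x)\le2$. Let $r$ be a point contained in $L(S)$ for every set $S$ that $x$ violates. Given a matching $z$ of size $\mu$ with $r\not\subseteq\cl(z)$, one can construct a matching of size $\mu+2$.
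\end{lem}
\begin{proof}
By (E3), $z$ is a matching of $\cL/r$. Also $\ex_r(x)\le3<|x|-|z|$. Apply Lemma~\ref{lem:walk} with $Q=r$ to obtain $u$ and $D$. If $u$ is not independent in $\cL$, then the second conclusion with $Q'=0$ says that $x$ violates $D$ and $L(D)\cap r=0$. This contradicts the choice of $r$, so $u$ is the required matching.
\end{proof}

\begin{lem}\label{lem:unproject}
Let $x$ be a flower of size $\nu+2$ with circuit $C$. Let $q,q'$ be distinct points with $q\subseteq L(C)$. Given a matching $z$ of $\cL/(q+q')$ of size $\nu-2$, one can construct a matching of size $\nu$ of $\cL/q$ or of $\cL/q'$.
\end{lem}
\begin{proof}
Let $Q:=q+q'$. Since $\ex_Q(x)\le3<|x|-|z|$, Lemma~\ref{lem:walk} gives $u$ and $D$ with $|u|=\nu$. Suppose that $u$ is independent in neither $\cL/q$ nor $\cL/q'$. Then $L(D)\cap Q\subseteq q\cap q'=0$, and $x(D)>b_q(D)=b(D)$. The inequality gives $C\subseteq D$. Hence $q\subseteq L(D)\cap Q$, a contradiction.
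\end{proof}

To \emph{shrink} a set $C\subseteq V$, we replace its elements by a single element $c$ with $L_c:=L(C)$. We denote the resulting arrangement by $\cL^C$. A matching $y$ of $\cL$ gives a matching $y^C$ of $\cL^C$ of the same size, with $y^C(c):=y(C)$. Tight sets of $y^C$ correspond to tight sets of $y$, so $\cl(y^C)\subseteq\cl(y)$. Shrinking may increase the maximum size of a matching, but the next lemma shows when it can be undone.

\begin{lem}\label{lem:unshrink}
Let $x$ be a flower of size $\mu+2$ with circuit $C$. Let $\cM$ be a nonempty list of matchings of size $\mu$ such that
\[
L(C)\cap\bigcap_{y\in\cM}\cl(y)=0 .
\]
Given a matching $\hat z$ of $\cL^C$ of size $\mu+2$, one can construct a matching of $\cL$ of size $\mu+2$.
\end{lem}
\begin{proof}
Let $Q:=L(C)$, so that $b_Q(S)=b(S\cup C)-b(C)$. Note that $x(C)=b(C)+1$. In particular, $b(C)$ is odd and $Q\neq0$.

We first work in the restriction of $\cL$ to $V\setminus C$. Let $x_0$ and $z_0$ be the restrictions of $x$ and $\hat z$. Since $\ex(x)=1$, the vector $x_0$ is a matching of the quotient by $Q$, and its size is $\mu+1-b(C)$. Since $\hat z$ is independent, so is $z_0$, and
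\[
\ex_Q(z_0)\le b(C)-\hat z(c)<b(C)-\hat z(c)+1=|z_0|-|x_0| .
\]
Apply Lemma~\ref{lem:walk} to walk from $x_0$ towards $z_0$. We obtain an even vector $u$ on $V\setminus C$ with $|u|=\mu+3-b(C)$ and $\ex_Q(u)\le1$. As $z_0$ violates no set, the second conclusion with $Q'=0$ shows that $u$ is independent.

If $\ex_Q(u)=0$, let $J:=Q$. Otherwise let $D$ be the circuit of $u$ in the quotient by $Q$, and let $J:=L(D)\cap Q$. In the second case $b_Q(D)<u(D)\le b(D)$. So in both cases $J$ is a nonzero subspace of $L(C)$.

Let $x'$ agree with $x$ on $C$ and with $u$ on $V\setminus C$. It is even and has size $\mu+4$. For $S\subseteq V\setminus C$ and $C'\subseteq C$, the dimension formula gives
\begin{align*}
x'(S\cup C')-b(S\cup C')={}&\bigl[x(C')-b(C')\bigr]+\bigl[u(S)-b_Q(S)\bigr]\\
&-\bigl[\dim(L(S)\cap Q)-\dim(L(S)\cap L(C'))\bigr].
\end{align*}
The first two brackets are at most $1$ and the third is nonnegative. Hence $\ex(x')\le2$.

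We claim that $J\subseteq L(C')$ whenever $x'$ violates $S\cup C'$. This is clear if $C'=C$. If $C'\ne C$, then the first bracket is at most $0$, so the second equals $1$ and the third equals $0$. Thus $\ex_Q(u)=1$, $D\subseteq S$, and $J\subseteq L(S)\cap Q\subseteq L(C')$, as claimed.

Choose a point $r\subseteq J$. By the assumption on $\cM$, some $y\in\cM$ has $r\not\subseteq\cl(y)$. Lemma~\ref{lem:kernel}, applied to $x'$, $r$, and $y$, gives a matching of size $\mu+2$.
\end{proof}

\subsection{Algorithm}\label{sec:algo}

\begin{defn}[States and improvements]
A \emph{state} $(\cL,K,\cM)$ consists of an arrangement $\cL$, a subspace $K$, and a nonempty list $\cM$ of matchings of a common size $\nu$, such that $\bigcap_{y\in\cM}\cl(y)\subseteq K$. An \emph{improvement} of the state is either
\begin{enumerate}
\item a matching of $\cL$ of size $\nu+2$, or
\item a point $q\subseteq K$ together with a matching of $\cL/q$ of size $\nu$.
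\end{enumerate}
\end{defn}

Let $\cM^C:=(y^C)_{y\in\cM}$. For a point $q$ contained in the closure of every $y\in\cM$, let $\cM/q$ be obtained by replacing each $y$ with one of the vectors $y-2\chi_w$ of Lemma~\ref{lem:descend}. Closures only shrink under these operations. Hence $(\cL^C,K,\cM^C)$ and $(\cL/q,K/q,\cM/q)$ are states, with matchings of size $\nu$ and $\nu-2$, respectively.

\begin{center}
\fbox{\begin{minipage}{0.94\linewidth}
\textbf{Algorithm 1.} \textsc{Search}$(\cL,K,\cM)$\\
\textbf{Output:} An improvement, or the answer ``maximum''.
\begin{enumerate}\itemsep0em
\item If $K\not\subseteq\cl(y)$ for some $y\in\cM$, return $y$ with a point $q\subseteq K$ such that $q\not\subseteq\cl(y)$.
\item Fix $y\in\cM$. If $b(\{v\})=y(v)+1$ for every $v\notin Z(y)$, return ``maximum''.
\item Choose $v\notin Z(y)$ with $b(\{v\})\ge y(v)+2$, and let $x:=y+2\chi_v$. If $x$ is a matching, return it. Otherwise let $C$ be the circuit of the flower $x$.
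\item If $L(C)\cap K=0$, call \textsc{Search}$(\cL^C,K,\cM^C)$.
\item Otherwise choose a point $q\subseteq L(C)\cap K$ and call \textsc{Search}$(\cL/q,K/q,\cM/q)$.
\item If the call returned ``maximum'', return ``maximum''. Otherwise convert its improvement as in the proof of Lemma~\ref{lem:search} and return the result.
\end{enumerate}
\end{minipage}}
\end{center}

\begin{lem}\label{lem:search}
Algorithm 1 terminates after at most $|V|+\dim K$ recursive calls. It returns an improvement, or it correctly reports that the matchings in $\cM$ have maximum size.
\end{lem}
\begin{proof}
The output of Step 1 is an improvement by (E3). If we pass Step 1, then $K=\bigcap_{y\in\cM}\cl(y)$, so the call in Step 5 is well defined. In Step 3 the circuit contains $v$, and $x$ does not violate $\{v\}$, so $|C|\ge2$. Each call therefore decreases $|V|+\dim K$.

Suppose that the test of Step 2 succeeds. Every matching $z$ satisfies $z(Z(y))\le b(Z(y))=y(Z(y))$. For $v\notin Z(y)$, it satisfies $z(v)\le y(v)$, because $z(v)$ and $y(v)$ are even. So $y$ has maximum size.

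A matching $z$ of $\cL$ gives a matching of $\cL^C$ of size $|z|$. By (E2) and (E3), it also gives a matching of $\cL/q$ of size at least $|z|-2$. Hence the answer ``maximum'' remains correct when it is passed on in Step 6. It remains to convert improvements, and there are two cases.

\medskip\noindent\textbf{Case 1.} The call was made in Step 5.

An improvement of the first kind is a matching of $\cL/q$ of size $\nu$. Together with $q$, it is an improvement of $(\cL,K,\cM)$. An improvement of the second kind is a matching of $\cL/(q+q')$ of size $\nu-2$, for some point $q'\subseteq K$ distinct from $q$. Since $q\subseteq L(C)$, Lemma~\ref{lem:unproject} turns it into a matching of size $\nu$ of $\cL/q$ or of $\cL/q'$. Either one is an improvement.

\medskip\noindent\textbf{Case 2.} The call was made in Step 4.

An improvement of the first kind is converted by Lemma~\ref{lem:unshrink} with $\mu=\nu$. An improvement of the second kind consists of a point $q\subseteq K$ and a matching of size $\nu$ of $\cL^C/q=(\cL/q)^C$. We check that Lemma~\ref{lem:unshrink} applies to $\cL/q$, with $\mu=\nu-2$ and the list $\cM/q$.

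The closures of the members of $\cM/q$ intersect inside $K/q$. Since $q\subseteq K$, we have
\[
(L(C)+q)\cap K=(L(C)\cap K)+q=q .
\]
Hence the assumption on the list holds.

To find the required flower, let $D$ be the circuit of $y$ in $\cL/q$. We have $q\subseteq L(D)$ and $q\not\subseteq L(C)$, so there is an element $w\in D\setminus C$. By Lemma~\ref{lem:descend}, $y-2\chi_w$ is a matching of $\cL/q$ none of whose tight sets contains $v$. By (E1), the vector $x-2\chi_w$ has excess at most one in $\cL/q$. It agrees with $x$ on $C$, and $b_q$ agrees with $b$ on the subsets of $C$. So it is a flower of $\cL/q$ of size $\nu$ with circuit $C$.

Lemma~\ref{lem:unshrink} now gives a matching of $\cL/q$ of size $\nu$. Together with $q$, it is an improvement.
\end{proof}

\subsection{Proof of Theorem \ref{thm:matching}}\label{sec:impl}

We first record the operations that can be performed on presentations.

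\begin{lem}\label{lem:oracle}
Given presentations of subspaces of $\D^d$, one can compute in polynomial time:
\begin{enumerate}\itemsep0em
\item their dimensions,
\item presentations of their sum and of their intersection, and
\item for two of them with $L\not\subseteq L'$, a set $I\subseteq\{1,\dots,d\}$ such that $L\cap\D^I$ is a point not contained in $L'$. Here $\D^I$ is the subspace of vectors supported on $I$.
\end{enumerate}
\end{lem}
\begin{proof}
The subspace presented by $(A,B)$ has dimension
\begin{equation}\label{eq:dim}
\rk\begin{pmatrix}A\\ B\end{pmatrix}-\rk A,
\end{equation}
which is computable by Theorem~\ref{thm:nc}. The sum of the subspaces presented by $(A_j,B_j)$ consists of the vectors $\sum_jB_j\xi_j$ with $A_j\xi_j=0$ for all $j$. Their intersection consists of the vectors $B_1\xi_1$ with $A_j\xi_j=0$ and $B_j\xi_j=B_1\xi_1$ for all $j$. This proves the first two items. Containment can then be tested by comparing dimensions.

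For the third item, delete coordinates one at a time to find a minimal $I$ with $L\cap\D^I\not\subseteq L'$. If $L\cap\D^I$ had dimension at least two, then two coordinates in $I$ would be linearly independent functionals on it. Their kernels would span $L\cap\D^I$, so one of the kernels would not lie in $L'$. This contradicts the minimality of $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matching}]
Let $\cL$ be the input arrangement in $\D^d$. Start with the list $\cM$ containing only the zero vector. In each round, set $K_0:=\bigcap_{y\in\cM}\cl(y)$ and run \textsc{Search}$(\cL,K_0,\cM)$.
\begin{itemize}\itemsep0em
\item If the answer is ``maximum'', output a member of $\cM$.
\item If a larger matching is returned, make it the only member of $\cM$.
\item If a point $q\subseteq K_0$ and a matching $z$ of $\cL/q$ are returned, add $z$ to $\cM$. Here $z$ is a matching of $\cL$, and $q\not\subseteq\cl(z)$ by (E3), so $\dim K_0$ decreases.
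\end{itemize}
Matchings have size at most $d$. Hence there are $O((d+1)^2)$ rounds, and $\cM$ has at most $d+1$ members. The output is correct by Lemma~\ref{lem:search}.

We next show that presentations do not grow with the depth of the recursion. The subspace $K_0$ is an intersection of at most $d+1$ sums of input subspaces. A state inside the recursion is described by a partition of $V$, which records the shrunk sets, and by the sum $N\subseteq K_0$ of the points chosen in Step 5. We represent subspaces of $\D^d/N$ by their preimages, and each point of $\D^d/N$ by a point of $\D^d$ outside $N$. For the rest of this proof, $L(\cdot)$ refers to the input arrangement.

In Step 1, we use Lemma~\ref{lem:oracle} to choose a point of $K_0$ outside $L(Z(y))+N$. In Step 5, we have
\[
(L(C)+N)\cap K_0=(L(C)\cap K_0)+N,
\]
so we may choose a point of $L(C)\cap K_0$ outside $N$. Each of these points has the form $L(S)\cap K_0\cap\D^I$ for some $S\subseteq V$ and some $I$. Its presentation has polynomial size and does not refer to earlier points. The subspace $N$ is a sum of at most $d$ such points.

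The conversions in Step 6 return only points that were chosen in Steps 1 and 5. The only other point they use is the point $r$ of Lemma~\ref{lem:unshrink}. It is chosen in an intersection of at most two subspaces of the form $L(S)+N'$, where $N'$ is $N$ or $N+q$, and it is discarded after that application of the lemma.

Thus every rank function that we use can be evaluated in polynomial time. Excesses, circuits, and largest tight sets are then found by submodular function minimization~\cite{Sch}. Every vector that occurs has excess $O(d+1)$ and size $O(d+1)$ in absolute value, so its entries are $O(d+1)$ in absolute value. Each walk in Lemma~\ref{lem:walk} therefore has polynomially many steps. Each call of \textsc{Search} makes at most one recursive call and at most two walks, so the total running time is polynomial.
\end{proof}

\begin{rem}\label{rem:cert}
When the algorithm stops, the deepest call provides a subspace $N$ and a partition $\cP$ of $V$, formed by $Z(y)$ (if nonempty) and the remaining shrunk or single elements. The size of the output equals
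\[
2\dim N+\sum_{X\in\cP}2\lfloor b_N(X)/2\rfloor .
\]
By (E2) and (E3), this expression bounds the size of every matching. So the algorithm also produces an optimality certificate of the form in Lov\'asz's min-max theorem~\cite{L81}.
\end{rem}

\section{Hypergraph Orientations}\label{sec:orient}

In this section, we prove Theorems~\ref{thm:rep} and~\ref{thm:main}. Section~\ref{sec:trunc} describes the in-degree vectors by two truncations, and Section~\ref{sec:rep} represents the resulting function by a symbolic arrangement. In both sections, $G=(V,E)$ and $k$ satisfy the assumptions of Theorem~\ref{thm:rep}, and $n:=|V|$.

For $X\subseteq V$, let $E[X]$ be the set of hyperedges contained in $X$, and let $i(X):=|E[X]|$. For a partition $\cP$, let $\delta(\cP)$ be the set of hyperedges that meet at least two of its parts.

\subsection{Two Truncations}\label{sec:trunc}

In an orientation with in-degree vector $y$, exactly $y(X)-i(X)$ hyperedges enter $X$. By Hall's theorem, an integer vector $y$ with $|y|=|E|$ and $y(X)\ge i(X)$ for all $X$ is the in-degree vector of some orientation, and bipartite matching finds one. Hence $y\in\Z^V$ is the in-degree vector of a $k$-hyperarc-connected orientation if and only if
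\begin{equation}\label{eq:indeg}
|y|=|E|\qquad\text{and}\qquad y(X)\ge i(X)+k\quad\text{for all }\emptyset\ne X\subsetneq V .
\end{equation}
We take the complemented truncation of~\cite{BCKS} with $f=-i$ and $\lambda=k$, add a modular term and a constant, and truncate again:
\[
m(S):=(-i-k)^\vee(V\setminus S),\qquad g(S):=|E|+k-k|S|+m(S),\qquad b:=(g-k)^\vee .
\]

\begin{lem}\label{lem:trunc}
We have $b(V)=|E|-kn\ge0$ and $g(\{v\})\ge k$ for all $v\in V$. A vector $y\in\Z^V$ satisfies \eqref{eq:indeg} if and only if $x:=y-k\chi_V$ satisfies $|x|=b(V)$ and $x(S)\le b(S)$ for all $S\subseteq V$.
\end{lem}
\begin{proof}
Suppose that $|y|=|E|$, or equivalently that $|x|=|E|-kn$. The inequalities $x(S)\le b(S)$ all hold if and only if $x(S)\le g(S)-k$ for every nonempty $S$. The latter inequality reads $y(S)\le|E|+m(S)$, that is,
\[
y(V\setminus S)\ge\sum_{X\in\cP}(i(X)+k)\qquad\text{for every partition }\cP\text{ of }V\setminus S .
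\]
As $S$ ranges over the nonempty sets, these are exactly the inequalities of \eqref{eq:indeg} and their sums over the parts of $\cP$. So the two systems of inequalities are equivalent when $|y|=|E|$.

By assumption, some $y$ satisfies \eqref{eq:indeg}. For the corresponding $x$, we have $x\ge0$ and
\[
|E|-kn=|x|\le b(V)\le g(V)-k=|E|-kn .
\]
This determines $b(V)$ and completes the proof of the equivalence. Finally, $0\le x(v)\le g(\{v\})-k$ for every $v$.
\end{proof}

\subsection{Representation}\label{sec:rep}

We need two classical results. The first is Rado's theorem in its linear form, and the second is the geometric form of the Dilworth truncation.

\begin{prop}[Rado~\cite{Rado}]\label{prop:rado}
Let $(\Lambda_e)_{e\in F}$ be subspaces of a real vector space. The maximum rank of a family containing one vector from each $\Lambda_e$ is
\[
\min_{F'\subseteq F}\Bigl(|F\setminus F'|+\dim\sum_{e\in F'}\Lambda_e\Bigr).
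\]
\end{prop}

\begin{prop}[Lov\'asz~\cite{L77}]\label{prop:lovasz}
Let $(W_v)_{v\in V}$ be nonzero subspaces of a finite-dimensional real vector space, with rank function $p$. There is a hyperplane $H$ such that $(W_v\cap H)_{v\in V}$ has rank function $(p-1)^\vee$.
\end{prop}

We now define the arrangement. For each $e\in E$, fix a vertex $v_e\in e$. Let $R$ be the pencil with rows indexed by $E$ and columns indexed by $V\times\{1,\dots,k\}$, whose row $e$ is
\[
\sum_{v\in e\setminus\{v_e\}}\ \sum_{j=1}^k a_{e,v,j}\,\bigl(\chi_{(v,j)}-\chi_{(v_e,j)}\bigr).
\]
Here the $a_{e,v,j}$ are distinct variables. Let $d:=|E|-kn$, and let $\Gamma$ be an $|E|\times d$ matrix of further distinct variables. For $S\subseteq V$, let $R_S$ and $M_S$ consist of the rows of $R$ and of $(R\ \ \Gamma)$ indexed by $E[V\setminus S]$. Let $\Pi$ be the projection $(\alpha,\beta)\mapsto\beta$ onto the last $d$ coordinates. We set
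\begin{equation}\label{eq:Lv}
L_v:=\Pi(\ker M_{\{v\}})\subseteq\D^d\qquad(v\in V).
\end{equation}
Thus $(M_{\{v\}},\Pi)$ is a presentation of $L_v$. It has polynomial size, since $kn\le|E|$.

The pencil $R$ realizes the first truncation. Let $R^0$ be obtained from $R$ by substituting algebraically independent real numbers for the variables.

\begin{lem}\label{lem:first}
For every $S\subseteq V$, the matrices $R_S$ over $\D$ and $R^0_S$ over $\R$ have the same rank, namely
\[
g(S)+k(n-1)-|E|+i(V\setminus S).
\]
In particular, $R^0$ has rank $k(n-1)$.
\end{lem}
\begin{proof}
Let $U:=V\setminus S$ and $F:=E[U]$, and define
\[
\rho:=\min\bigl\{|\delta(\cP)\cap F|+k(|U|-|\cP|)\colon \cP\text{ is a partition of }U\bigr\}.
\]
Since $|\delta(\cP)\cap F|=i(U)-\sum_{X\in\cP}i(X)$, we have $\rho=i(U)+k|U|+m(S)$. This equals the expression in the lemma.

Let $\cP$ be a partition of $U$ and let $X\in\cP$. The rows indexed by $E[X]$ are supported on $k|X|$ columns. They annihilate the $k$ characteristic vectors of the sets $X\times\{j\}$, so they have rank at most $k(|X|-1)$. Summing over the parts and adding the remaining rows gives $\rk R_S\le\rho$ over $\D$.

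Row $e$ of $R^0$ is a generic vector of the subspace $\Lambda_e$ spanned by the vectors $\chi_{(v,j)}-\chi_{(v_e,j)}$. Hence $R^0_S$ attains the maximum in Proposition~\ref{prop:rado}. For $F'\subseteq F$, let $\cP$ be the partition of $U$ into the components of $(U,F')$. Then $\dim\sum_{e\in F'}\Lambda_e=k(|U|-|\cP|)$ and $F\setminus F'\supseteq\delta(\cP)\cap F$. Therefore $\rk R^0_S\ge\rho$, and Theorem~\ref{thm:nc} shows that both ranks equal $\rho$.

Finally, let $S=\emptyset$. In a $k$-hyperarc-connected orientation, $k$ hyperedges enter every part of a partition $\cP$ of $V$ with $|\cP|\ge2$. So $|\delta(\cP)|\ge k|\cP|$ for such partitions. The minimum defining $\rho$ is thus attained by $\{V\}$ and equals $k(n-1)$.
\end{proof}

The matrix $\Gamma$ realizes the second truncation.

\begin{lem}\label{lem:second}
The arrangement \eqref{eq:Lv} has rank function $b$.
\end{lem}
\begin{proof}
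We first find a real substitution under which the rank function is $b$. Let $W:=\R^E/\col R^0$, where $\col$ denotes the column space. Then $\dim W=d+k$. Let $W_v\subseteq W$ be the image of the coordinate subspace of the hyperedges containing $v$. By Lemma~\ref{lem:first},
\[
\dim\sum_{v\in S}W_v=\bigl(|E|-i(V\setminus S)\bigr)+\rk R^0_S-k(n-1)=g(S).
\]
For every $j$, we have $((g-j)^\vee-1)^\vee=(g-j-1)^\vee$, because for given inner parts the minimum is attained when each of them is its own outer part. Since $g(\{v\})\ge k$ for all $v$, we can apply Proposition~\ref{prop:lovasz} $k$ times. We obtain a subspace $H\subseteq W$ of dimension $d$ such that $(W_v\cap H)_{v\in V}$ has rank function $(g-k)^\vee=b$.

Let $\Gamma^0$ be a real matrix whose columns represent a basis of $H$. Let $M^0_S$ and $L^0_v$ be defined from $R^0$ and $\Gamma^0$ in the same way as $M_S$ and $L_v$. The isomorphism $\R^d\to H$ induced by $\Gamma^0$ maps $L^0_v$ onto $W_v\cap H$. Hence $(L^0_v)_{v\in V}$ has rank function $b$.

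Moreover, $\dim(W_v\cap H)=\dim W_v-k$ implies that $W_v+H=W$. This says that $M^0_{\{v\}}$ has full row rank. By Theorem~\ref{thm:nc}, so does $M_{\{v\}}$ over $\D$, and hence so does $M_X$ for every nonempty $X\subseteq V$.

\emph{Lower bound.} Let $S\ne\emptyset$. The subspace $L(S)$ is presented by the block diagonal pencil $A$ with blocks $M_{\{v\}}$ for $v\in S$, together with $B=(\Pi\ \cdots\ \Pi)$. The pencil $A$ has full row rank both over $\D$ and after the substitution. By Theorem~\ref{thm:nc}, the substitution cannot increase the first term of \eqref{eq:dim}. Therefore
\[
\dim L(S)\ge\dim\sum_{v\in S}L^0_v=b(S).
\]

\emph{Upper bound.} Let $X\neq\emptyset$. For $v\in X$, the rows of $M_X$ are among those of $M_{\{v\}}$, so $L(X)\subseteq\Pi(\ker M_X)$. The kernel of $\Pi$ on $\ker M_X$ is $\ker R_X\times\{0\}$. Using the full row rank of $M_X$ and Lemma~\ref{lem:first}, we get
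\[
\dim L(X)\le\bigl(kn+d-i(V\setminus X)\bigr)-\bigl(kn-\rk R_X\bigr)=g(X)-k .
\]
Summing over the parts $X$ of a partition of $S$ gives $\dim L(S)\le b(S)$.
\end{proof}

Lemmas~\ref{lem:trunc} and~\ref{lem:second} together prove Theorem~\ref{thm:rep}.

\subsection{Proof of Theorem \ref{thm:main}}

We use the following result to handle instances that are infeasible even without the parity constraint.

\begin{thm}[Frank, Kir\'aly, Kir\'aly~\cite{FKK}; see also~\cite{BCKS}]\label{thm:FKK}
One can decide in polynomial time whether a hypergraph has a $k$-hyperarc-connected orientation.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The case $|V|=1$ is trivial. A hyperedge $\{v\}$ has a forced head and enters no set, so we delete it and switch the parity required at $v$. By Theorem~\ref{thm:FKK}, we may assume that $G$ has a $k$-hyperarc-connected orientation. Let $\cL$ be the arrangement of Theorem~\ref{thm:rep}, with rank function $b$.

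Let $T':=T$ if $k$ is even, and $T':=V\setminus T$ if $k$ is odd. For each $v\in T'$, add a new coordinate to the ambient space and add its unit vector to $L_v$. The resulting symbolic arrangement $\cL'$ has rank function $b'(S)=b(S)+|S\cap T'|$. Its bases are the vectors
\[
x=y-k\chi_V+\chi_{T'},
\]
where $y$ is the in-degree vector of a $k$-hyperarc-connected orientation. The in-degree $y(v)$ has the required parity exactly when $x(v)$ is even. We therefore need a base of $\cL'$ with as few odd entries as possible.

Find a maximum-size matching $z$ of $\cL'$ by Theorem~\ref{thm:matching}. If a base has $t$ odd entries, then decreasing each of them by one gives a matching of size $b'(V)-t$. So every base has at least $b'(V)-|z|$ odd entries.

Conversely, start from $x:=z$. As long as $|x|<b'(V)$, the set $V$ is not tight, and we add $\chi_v$ to $x$ for some $v\notin Z(x)$. This preserves independence. After $b'(V)-|z|$ steps we reach a base with at most that many odd entries, which is optimal. We recover $y$ from $x$ and find an orientation with in-degree vector $y$ by bipartite matching. It is $k$-hyperarc-connected by \eqref{eq:indeg}, and it minimizes the number of wrong parities. In particular, a $T$-odd $k$-hyperarc-connected orientation exists if and only if $|z|=b'(V)$.
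\end{proof}

\section{Conclusion}

We showed that the in-degree vectors of $k$-hyperarc-connected orientations are, up to a translation, the bases of a symbolic arrangement, and that matchings in symbolic arrangements can be computed deterministically. This gives a polynomial-time algorithm for the parity-constrained orientation problem of Frank and Kir\'aly.

Some questions remain. Infeasible instances have certificates that can be checked in polynomial time (Remark~\ref{rem:cert}), but these involve a subspace over $\D$. We do not know how to express them by vertex sets and edge sets alone. Our running time is a polynomial of high degree, and an algorithm that works directly on the graph would be desirable. Finally, can parity constraints be combined with the additional $(s,t)$-connectivity requirement studied in~\cite{BCKS,FKK}?

\begin{thebibliography}{99}\itemsep0em
\bibitem{BCKS} K.~B\'erczi, K.~Chandrasekaran, T.~Kir\'aly, and D.~P. Szabo. $\{s,t\}$-separating principal partition sequence of submodular functions. arXiv:2510.25664, 2025.
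\bibitem{Cohn} P.~M. Cohn. \emph{Skew Fields: Theory of General Division Rings}. Cambridge University Press, 1995.
\bibitem{Edm} J.~Edmonds. Paths, trees, and flowers. \emph{Canad. J. Math.}, 17, 1965.
\bibitem{Egres} Egerv\'ary Research Group. Parity constrained strongly connected orientations. \emph{Egres Open} problem collection.
\bibitem{FR} M.~Fortin and C.~Reutenauer. Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank. \emph{S\'em. Lothar. Combin.}, 52, 2004.
\bibitem{FJS} A.~Frank, T.~Jord\'an, and Z.~Szigeti. An orientation theorem with parity conditions. \emph{Discrete Appl. Math.}, 115, 2001.
\bibitem{FKK} A.~Frank, T.~Kir\'aly, and Z.~Kir\'aly. On the orientation of graphs and hypergraphs. \emph{Discrete Appl. Math.}, 131, 2003.
\bibitem{FK} A.~Frank and Z.~Kir\'aly. Graph orientations with edge-connection and parity constraints. \emph{Combinatorica}, 22, 2002.
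\bibitem{FT} A.~Frank and \'E.~Tardos. Generalized polymatroids and submodular flows. \emph{Math. Program.}, 42, 1988.
\bibitem{Fuj} S.~Fujishige. Structures of polyhedra determined by submodular functions on crossing families. \emph{Math. Program.}, 29, 1984.
\bibitem{GGOW} A.~Garg, L.~Gurvits, R.~Oliveira, and A.~Wigderson. Operator scaling: theory and applications. \emph{Found. Comput. Math.}, 20, 2020.
\bibitem{IQS} G.~Ivanyos, Y.~Qiao, and K.~V. Subrahmanyam. Constructive non-commutative rank computation is in deterministic polynomial time. \emph{Comput. Complexity}, 27, 2018.
\bibitem{JK} P.~M. Jensen and B.~Korte. Complexity of matroid property algorithms. \emph{SIAM J. Comput.}, 11, 1982.
\bibitem{KS} T.~Kir\'aly and J.~Szab\'o. A note on parity constrained orientations. \emph{Combinatorica}, 29, 2009.
\bibitem{L77} L.~Lov\'asz. Flats in matroids and geometric graphs. In \emph{Combinatorial Surveys}, Academic Press, 1977.
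\bibitem{L80} L.~Lov\'asz. Matroid matching and some applications. \emph{J. Combin. Theory Ser. B}, 28, 1980.
\bibitem{L81} L.~Lov\'asz. The matroid matching problem. In \emph{Algebraic Methods in Graph Theory}, North-Holland, 1981.
\bibitem{MPS} M.~Makai, G.~Pap, and J.~Szab\'o. Matching problems in polymatroids without double circuits. In \emph{IPCO}, 2007.
\bibitem{NW} C.~St.~J.~A. Nash-Williams. On orientations, connectivity and odd-vertex-pairings in finite graphs. \emph{Canad. J. Math.}, 12, 1960.
\bibitem{Neb} L.~Nebesk\'y. A new characterization of the maximum genus of a graph. \emph{Czechoslovak Math. J.}, 31, 1981.
\bibitem{Rado} R.~Rado. A theorem on independence relations. \emph{Quart. J. Math.}, 13, 1942.
\bibitem{RW} O.~E. Raz and A.~Wigderson. Subspace arrangements, graph rigidity and derandomization through submodular optimization. In \emph{Building Bridges II}, Springer, 2019.
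\bibitem{Sch} A.~Schrijver. A combinatorial algorithm minimizing submodular functions in strongly polynomial time. \emph{J. Combin. Theory Ser. B}, 80, 2000.
\bibitem{Wh} W.~Whiteley. The union of matroids and the rigidity of frameworks. \emph{SIAM J. Discrete Math.}, 1, 1988.
\end{thebibliography}

\end{document}
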